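# Optimal AND testing, and polynomial removal lemmas for intersecting families and polymorphisms

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that if $f(x\wedge y)=f(x)\wedge f(y)$ fails with probability $\varepsilon$, then $f$ is $\sqrt{12\varepsilon}$-close to a constant or an AND. This is optimal up to the constant and answers a question of Filmus, Lifshitz, Minzer and Mossel.

We then prove dimension-free polynomial bounds for approximate polymorphisms of every Boolean function, every monotone predicate, and the predicate of linear orders, under arbitrary full-support distributions. We also replace the tower-type bound in the Friedgut–Regev removal lemma for Kneser graphs by a polynomial whose exponent is optimal within a factor of two. The removal proofs use a minimum-relative-entropy coupling in place of a regularity lemma.

## 1. Introduction

Let $P\subseteq\{0,1\}^m$ and let $\mu$ be a distribution with support $P$. Sample an $n\times m$ matrix with independent rows from $\mu$, and call its columns $X_1,\dots,X_m$. The *error* of $f_1,\dots,f_m\colon\{0,1\}^n\to\{0,1\}$ is
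$$\Pr[(f_1(X_1),\dots,f_m(X_m))\notin P].$$
A tuple with error zero is a (generalized) *polymorphism* of $P$. In judgement aggregation, rows are voters, columns are issues, and the error is the probability of an inconsistent outcome. Distances from $f_j$ are measured under the law $\mu_j^n$ of $X_j$. We write $\mu_p$ for the $p$-biased product measure.

### Previous results

**The AND test.** The test was proposed by Parnas, Ron and Samorodnitsky [PRS]. Nehama [N] proved that error $\varepsilon$ implies distance $O((n\varepsilon)^{1/3})$. Filmus, Lifshitz, Minzer and Mossel [FLMM] removed the dependence on $n$ at a superpolynomial cost. Their Open Question 1 asks for the optimal dependence. They also conjecture a polynomial dependence in their one-sided theorem (Theorem 1.5 there).

**General predicates.** Chase, Filmus, Minzer, Mossel and Saurabh [CFMMS] proved that small error implies small distance from a polymorphism when $P$ is the graph of a Boolean function and $\mu$ is uniform. Alekseev and Filmus [AF] proved this for all $P$ and $\mu$, with tower-type bounds. For parity predicates they obtained a linear bound.

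**Arrow's theorem.** Keller [K] proved a polynomial bound for uniformly random rankings. Mossel, Oleszkiewicz and Sen [MOS] proved stability for general distributions. We know of no earlier polynomial bound in that generality.

**Kneser graphs.** The graph $K(n,k)$ has the $k$-subsets of $[n]$ as vertices, with disjoint sets adjacent. Friedgut and Regev [FR] proved, for fixed $k/n<1/2$ and for graph powers, that a set spanning a $\delta$ fraction of the edges becomes independent after deleting an $\varepsilon$ fraction of the vertices. Their $1/\delta$ is a tower of height $O(\log(1/\varepsilon))$. Das and Tran [DT] treated families whose size is close to that of a union of stars.

### New results

**Theorem 1.** Let $f\colon\{0,1\}^n\to\{0,1\}$ have mean $\alpha>0$, and suppose that $\Pr[f(x\wedge y)\ne f(x)\wedge f(y)]\le\varepsilon$ for independent uniform $x,y$. Then the distance from $f$ to the nearest constant or AND is at most
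$$\min\{\alpha,\,12\varepsilon/\alpha\}\le\sqrt{12\varepsilon}.$$
The order $\sqrt\varepsilon$ is best possible.

Let $G^d$ be the tensor power of a graph $G$, in which two $d$-tuples are adjacent if they are adjacent in every coordinate.

**Theorem 2.** Let $k,d\ge1$, $n\ge2k+2$, and
$$C=1+\frac{2(n+1)}{n-2k-1}.$$
A vertex set spanning a $\delta$ fraction of the edges of $K(n,k)^d$ can be made independent by deleting at most a $\delta^{1/C}$ fraction of the vertices of the graph.

As $n\to\infty$ with $k/n\to p\in(0,1/2)$, the exponent $C$ tends to $1+2/(1-2p)$. We show that no exponent below $1+1/(1-2p)$ is possible. The theorem also covers $k=o(n)$ and the powers $K_q^d$ of complete graphs with $q\ge4$.

**Theorem 3.** Suppose that $P$ is one of the following:

- **(a)** a monotone predicate, meaning that $y\le x\in P$ implies $y\in P$;
- **(b)** the graph $\{(g(x),x)\}$ of an arbitrary Boolean function $g$;
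- **(c)** the set of linear orders on a fixed set of candidates, encoded by pairwise comparisons.

For every $\mu$ with support $P$ there are $c,C>0$, independent of $n$, such that every tuple with error $\varepsilon$ is $C\varepsilon^c$-close, in each coordinate, to a polymorphism of $P$. In case (a), one only changes values from 1 to 0.

Two further consequences appear in Section 6. Intersecting families are essentially contained in intersecting juntas of polynomial size, where [FR] gave tower size. The one-sided theorem of [FLMM] holds with polynomial dependence, as conjectured.

## 2. The AND test

Fix a Boolean function $f$ and a measure $\mu_p$. For $R\subseteq[n]$ put
$$I(R)=\mathbb E\operatorname{Var}(f\mid x_{[n]\setminus R})=\sum_{T\cap R\ne\varnothing}\widehat f(T)^2 .$$
This is the squared $L^2$ distance from $f$ to the functions that do not depend on $R$. It is monotone and subadditive in $R$. It equals $\Pr[f(x)=1,f(x')=0]$, where $x'$ is obtained from $x$ by resampling $R$. By rounding, $f$ is $2I(R)$-close to a Boolean function that does not depend on $R$.

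**Proof of Theorem 1.** Take $p=1/2$. Let $y$ be uniform on $f^{-1}(1)$, and let $Z$ be its set of zeros. The function $x\mapsto f(x\wedge y)$ does not depend on $Z$, so
$$\mathbb E\,I(Z)\le\Pr[f(x\wedge y)\ne f(x)]\le\varepsilon/\alpha.\tag{1}$$
Let $S=\{i:\Pr[i\in Z]<1/3\}$. For uniform $x$, define
$$u=\Pr[f=1,\ x_S\ne\mathbf1],\quad a=\Pr[f=1,\ x_S=\mathbf1],\quad b=\Pr[f=0,\ x_S=\mathbf1].$$

For $i\in S$,
$$I(\{i\})=\tfrac14\mathbb E|f(x^{i\to1})-f(x^{i\to0})|\ge\tfrac\alpha2(1-2\Pr[i\in Z])\ge\tfrac\alpha6.$$
Since $\Pr[Z\cap S\neq\varnothing]=u/\alpha$, inequality (1) gives $u\le6\varepsilon/\alpha$.

Every $T\not\subseteq S$ meets $Z$ with probability at least $1/3$. Hence (1) also gives $I([n]\setminus S)\le3\varepsilon/\alpha$. The subcube $x_S=\mathbf1$ contributes $ab/(a+b)\ge\min(a,b)/2$ to this quantity. So $\min(a,b)\le6\varepsilon/\alpha$.

The distances from $f$ to $0$ and to $\mathrm{AND}_S$ are $u+a=\alpha$ and $u+b$. This proves the bound.

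For sharpness, fix $t\ge1$ and let $f(x)=1$ exactly when $x_1=\dots=x_t=0$ and $|x|>3n/8$. As $n\to\infty$, the error tends to $4^{-t}$. The distance to every constant and every AND is at least $2^{-t}-o(1)$. ∎

## 3. Relative entropy

Consider a *true law* $\pi$ and a *reference law* $\nu$ on the same finite space, with $\operatorname{supp}\pi\subseteq\operatorname{supp}\nu$. Write
$$D(U\mid V)=\mathbb E_\pi\log\frac{\pi(U\mid V)}{\nu(U\mid V)}\ge0,$$
and $D(U)$ when there is no conditioning. Logarithms are natural, and $d(a\|b)$ is the relative entropy between Bernoulli laws. Whenever we generate an additional variable, we use the same channel under both laws.

We use three standard facts.

**(D1)** $D(U,W\mid V)=D(U\mid V)+D(W\mid U,V)$. If $W$ is generated from $(U,V)$, the last term is zero, and therefore $D(W\mid V)\le D(U\mid V)$.

**(D2)** If $U$ and $V'$ are independent given $V$ under $\nu$, then
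$$D(U\mid V,V')=D(U\mid V)+\mathrm I_\pi(U;V'\mid V)\ge D(U\mid V),$$
where $\mathrm I_\pi$ is mutual information. Consequently, if $U_1,\dots,U_r$ are independent given $V$ under $\nu$, then $\sum_iD(U_i\mid V)\le D(U_1,\dots,U_r\mid V)$.

**(D3)** (Tensorization, as in [AG].) Let $U_1,\dots,U_n$ be independent under $\nu$, and generate $O_i$ from $U_i$ by independent channels. If $D(O_i)\le\eta D(U_i)$ for every $i$ and every true law of $U_i$, then $D(O)\le\eta D(U)$. To see this, sum over $i$ the inequalities
$$D(O_i\mid O_{<i})\le D(O_i\mid O_{<i},U_{<i})=D(O_i\mid U_{<i})\le\eta D(U_i\mid U_{<i}).$$

The following observation drives both removal lemmas.

**Lemma 4.** Suppose that $\pi$ minimizes $D(U,V)$ among all laws with the same marginals on $U$ and on $V$. Generate $W$ from $(U,V)$. If $U,V$ are independent given $W$ under $\nu$, then they are also independent given $W$ under $\pi$.

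*Proof.* The law $\pi'(u,v,w)=\pi(w)\pi(u\mid w)\pi(v\mid w)$ has the same $U$- and $V$-marginals as $\pi$. Its relative entropy is
$$D(W)+D(U\mid W)+D(V\mid W)=D(U,V)-\mathrm I_\pi(U;V\mid W).$$
Forgetting $W$ cannot increase relative entropy, so minimality forces the mutual information to vanish. ∎

The plan is as follows. A set that is far from independent contains a large matching, a reduction also used by Friedgut and Regev, following Fox. A matching is a coupling of two distributions of small relative entropy. We replace it by the coupling with the same marginals that minimizes relative entropy, and we show that this coupling is spread over many edges.

The argument is inspired by the entropic Talagrand inequality for Schrödinger bridges (see [CR]), and by the conditioning variables used in lower bounds for set disjointness.

## 4. Kneser graphs

For integers $0\le s\le t$, write $H(s,t)=\sum_{i=s+1}^t1/i$.

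**Lemma 5.** Let $A$ be a random $a$-subset of an $N$-set, with uniform reference law. Let $B$ be a uniformly random $b$-subset of $A$, where $1\le b\le a$. Then
$$D(B)\le\frac{H(N-b,N)}{H(N-a,N)}\,D(A).$$

*Proof.* Order $A$ uniformly as $e_1,\dots,e_a$, and put $d_t=D(e_t\mid e_{<t})$. Then $D(A)=\sum_{t\le a}d_t$ and $D(B)=\sum_{t\le b}d_t$. It suffices to show that $(N-t+1)d_t$ is nondecreasing in $t$.

Condition on $e_{<t}$, and let $M=N-t+1$ be the number of remaining elements. The variables $e_t,e_{t+1}$ are distinct and have a common law $q$. Let $\mathsf H$ denote Shannon entropy, and put
$$\Delta=\log M-\mathsf H(q),\qquad \chi=M\sum_iq_i^2-1.$$
Jensen's inequality gives $\Delta\le\log(1+\chi)\le\chi$.

Compare the law of $e_{t+1}$ given $e_t=i$ with $q$ conditioned on avoiding $i$. Nonnegativity of relative entropy, followed by Jensen's inequality, gives
$$\mathsf H(e_{t+1}\mid e_t)\le\mathsf H(q)+\sum_iq_i\log(1-q_i)\le\mathsf H(q)+\log\frac{M-1-\chi}{M}.$$
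Therefore
$$\log(M-1)-\mathsf H(e_{t+1}\mid e_t)\ge\Delta-\log\Big(1-\frac\chi{M-1}\Big)\ge\frac M{M-1}\Delta.$$
Averaging over $e_{<t}$ gives $(M-1)d_{t+1}\ge Md_t$. ∎

**Proof of Theorem 2.** Take a maximal matching inside the given set. Let $V$ be its vertex set and $\varepsilon$ the density of $V$. Deleting $V$ leaves an independent set. We may assume $\varepsilon>0$, and we must prove $\delta\ge\varepsilon^C$.

Let the reference law of $(X,Y)$ be uniform on ordered edges. The matching, with a random orientation, is a law on edges whose two marginals are uniform on $V$. Among all such laws choose $\pi$ minimizing $\Lambda=D(X,Y)$. Then
$$D(X)=D(Y)=K:=\log(1/\varepsilon).$$
Since $\pi$ is supported on a set of reference measure at most $\delta$, we have $\delta\ge e^{-\Lambda}$.

Put $w=\lfloor n/2\rfloor$. Independently in each of the $d$ coordinates, form $W_i$ by adding to $X_i$ a uniform $(w-k)$-subset of $L_i=[n]\setminus(X_i\cup Y_i)$. Under the reference law, given $W$, the sets $X_i\subseteq W_i$ and $Y_i\subseteq[n]\setminus W_i$ are uniform and independent. Lemma 4 therefore gives
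$$\Lambda=D(X,W)+D(Y,W)-D(W)\le2K+D(W\mid X)+D(W\mid Y).\tag2$$

Given $X_i$, knowing $Y_i$ is equivalent to knowing $L_i$, an $(n-2k)$-subset of an $(n-k)$-set. The same holds with $X_i,Y_i$ exchanged. Lemma 5 and (D3) give
$$D(W\mid X)\le\eta_1(\Lambda-K),\qquad D(W\mid Y)\le\eta_2(\Lambda-K),$$
where
$$\eta_1=\frac{H(n-w,n-k)}{H(k,n-k)},\qquad\eta_2=\frac{H(w,n-k)}{H(k,n-k)}.$$

Let $\kappa=1-\eta_1-\eta_2$ and $\omega_i=1/(i(n+1-i))$. Pairing $i$ with $n+1-i$ shows that
$$\kappa=\frac{\sum_{i=k+1}^{n-k}\omega_i\,|n+1-2i|}{(n+1)\sum_{i=k+1}^{n-k}\omega_i}\ge\frac{n-2k-1}{2(n+1)}.$$
The inequality holds because $\omega_i$ increases with $|n+1-2i|$, whose unweighted average is at least $(n-2k-1)/2$.

Now (2) yields $\Lambda\le(1+1/\kappa)K\le CK$, so $\delta\ge\varepsilon^C$. ∎

**Lower bound on the exponent.** Take $d=1$ and $k/n\to p$. Fix $Q\subseteq[n]$ of size $\lfloor n/2\rfloor$. Let $F$ consist of the sets $x$ for which $|x\cap Q|$ exceeds its mean by at least $t$ standard deviations.

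For a random edge, the two standardized statistics converge to Gaussians with correlation $-\rho$, where $\rho=p/(1-p)$. Let $n\to\infty$ and then $t\to\infty$. The density of $F$ is $\alpha=e^{-(1+o(1))t^2/2}$. A tail bound on the sum of the two Gaussians shows that the fraction of edges spanned by $F$ is at most $\alpha^{2/(1-\rho)-o(1)}$.

Apart from orbits of total measure tending to zero with $n$, each orbit of $\operatorname{Sym}(Q)\times\operatorname{Sym}([n]\setminus Q)$ induces a regular graph of positive degree. At least half of each such orbit in $F$ must be deleted. The exponent must therefore be at least $2/(1-\rho)=1+1/(1-2p)$.

## 5. Changing the distribution of a row

Call $S\subseteq\Sigma_1\times\dots\times\Sigma_m$ *down-closed* if each finite alphabet $\Sigma_j$ has a distinguished letter $0$, and replacing any coordinate of a point of $S$ by $0$ gives a point of $S$.

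**Lemma 6.** Let $\mu,\mu'$ have the same down-closed support $S$ and the same one-coordinate marginals. There is $c>0$ such that, for all $n$ and all $A_j\subseteq\Sigma_j^n$,
$$\mu'^n(X_j\in A_j\ \forall j)\le\mu^n(X_j\in A_j\ \forall j)^c.$$

When $S$ is the whole product, we may take $\mu'$ to be the product of the marginals. That case is a known consequence of reverse hypercontractivity [MOS].

*Proof.* Suppose that $z\in S$ is nonzero in two coordinates $j,l$. Let $z^j,z^l,z^{jl}$ be obtained by zeroing the indicated coordinates. Call
$$\Delta=\delta_z-\delta_{z^j}-\delta_{z^l}+\delta_{z^{jl}}$$
a *square*. Subtracting multiples of squares reduces $\mu'-\mu$ to a signed measure on points with at most one nonzero coordinate. This measure has zero marginals, so it is zero. Thus $\mu'-\mu=\sum_st_s\Delta_s$ for some squares $\Delta_s$.

First consider one step from a law $\rho$ to $\rho+t\Delta$, where $\rho$ gives mass at least $|t|$ to each point of the square. Write $\rho$ as $4|t|$ times the uniform law on these four points, plus a remainder. The step replaces that uniform law by the uniform law on a diagonal of the square.

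Reveal which rows use the remainder, together with their values. The revealed data have the same law in both experiments. The conditional probabilities $q_j$ of $X_j\in A_j$ are also the same. Under $\rho$, the columns are conditionally independent. Hence
$$(\rho+t\Delta)^n(X_j\in A_j\ \forall j)\le\mathbb E\min_jq_j\le\Big(\mathbb E\prod_jq_j\Big)^{1/m}=\rho^n(X_j\in A_j\ \forall j)^{1/m}.$$

Finally, move from $\mu$ to $\mu'$ in $N$ rounds, adding each $(t_s/N)\Delta_s$ in turn in every round. All intermediate measures are within $O(1/N)$ of the segment from $\mu$ to $\mu'$. For a sufficiently large $N$, independent of $n$, every step is therefore of the kind just analyzed. ∎

## 6. Monotone predicates

Let $N_r=\{0,1\}^r\setminus\{1^r\}$.

**Proposition 7.** Let $r\ge2$ and let $\mu$ have support $N_r$. There is $C$, independent of $n$, with the following property. Suppose that some law on matrices with rows in $N_r$ has column marginals $\pi_j$ supported on sets $A_j$. Then
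$$\mu^n(X_j\in A_j\ \forall j)\ge e^{-CK},\qquad K=\sum_j\mathrm{KL}(\pi_j\,\|\,\mu_j^n).$$

*Proof.* Let $\nu$ maximize Shannon entropy among laws on $N_r$ with the marginals of $\mu$. It has full support, since otherwise moving towards $\mu$ would increase entropy at an infinite rate. By Lagrange multipliers, $\nu$ is a product of Bernoulli laws with parameters $v_j\in(0,1)$, conditioned on $N_r$. By Lemma 6, it suffices to prove the proposition for $\nu$.

Use $\nu^n$ as the reference law of the matrix $Z=(X_1,\dots,X_r)$. Among laws with column marginals $\pi_j$, choose one minimizing $D(Z)$. It suffices to prove $D(Z)\le CK$.

Write $X_{-j}$ for the columns other than $j$, and put
$$B_j=D(X_j\mid X_{-j}).$$
Let $Y_j\in\{0,1\}^n$ indicate the rows in which $X_{-j}$ contains a zero, so that $X_j\le Y_j$. Generate $W_j$ by independently taking each entry from $X_j$ or from $Y_j$, with probability $1/2$ each. These choices are not recorded.

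**Step 1: conditional independence.** Consider one row under the reference law. If $W_{j,i}=0$, then $X_{j,i}=0$. If $W_{j,i}=1$, then $Y_{j,i}=1$, and $X_{j,i}$ is Bernoulli with parameter $2v_j/(1+v_j)$, whatever the other entries are. Thus $X_j$ and $X_{-j}$ are independent given $W_j$. By Lemma 4, this holds under the true law too. Consequently,
$$B_j-D(W_j\mid X_{-j})=D(X_j\mid W_j,X_{-j})=D(X_j\mid W_j)\le D(X_j)+D(W_j\mid X_j).\tag3$$

**Step 2: two contractions.** Given $X_j$, each entry of $W_j$ is an equal mixture of the entry of $Y_j$ and a constant. Convexity of relative entropy and (D3) give
$$D(W_j\mid X_j)\le\tfrac12D(Y_j\mid X_j).\tag4$$

Given $X_{-j}$, the entries with $Y_{j,i}=0$ are fixed. On the other entries, the channel from $X_j$ to $W_j$ halves the probability of a zero. For $b=1-v_j$, Taylor's formula gives
$$d(a\|b)=\int_b^a\frac{a-t}{t(1-t)}\,dt,\qquad d(\tfrac a2\|\tfrac b2)=\int_b^a\frac{a-t}{t(2-t)}\,dt.$$
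The second quantity divided by the first is a weighted average of $(1-t)/(2-t)$. This ratio extends continuously to all $a\in[0,1]$ and is always below $1/2$. By compactness and (D3), there is $\eta<1/2$, depending only on $\nu$, such that
$$D(W_j\mid X_{-j})\le\eta B_j.\tag5$$
Combining (3), (4) and (5),
$$(1-\eta)B_j\le D(X_j)+\tfrac12D(Y_j\mid X_j).\tag6$$

**Step 3: a cyclic inequality.** We claim that
$$\sum_jD(Y_j\mid X_j)\le\sum_jB_j.\tag7$$
Arrange the columns in a cycle. For $l\ne j$, let $R_{jl}$ be the set of rows having a zero in column $j$ and ones in all columns strictly between $j$ and $l$, going forwards. Let $V_{jl}$ be $X_l$ with the entries outside $R_{jl}$ replaced by $*$.

Starting from a zero of $X_j$, the variables $V_{j,j+1},V_{j,j+2},\dots$ reveal its row until another zero is found. Together with $X_j$, they therefore determine $Y_j$.

The history $H_{jl}=(X_j,V_{j,j+1},\dots,V_{j,l-1})$ determines $R_{jl}$ and is a function of $X_{-l}$. Under the reference law, given $X_{-l}$, the entries of $X_l$ on $R_{jl}$ are independent Bernoulli variables with parameter $v_l$, because those rows already contain a zero. So (D1) and (D2) give
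$$D(Y_j\mid X_j)\le\sum_{l\ne j}D(V_{jl}\mid H_{jl})\le\sum_{l\ne j}D(V_{jl}\mid X_{-l}).$$

For fixed $l$, the sets $R_{jl}$ are disjoint, since $j$ is the position of the last zero preceding $l$. The variables $V_{jl}$, $j\neq l$, are thus independent given $X_{-l}$ under the reference law. By (D2) and (D1),
$$\sum_{j\ne l}D(V_{jl}\mid X_{-l})\le B_l.$$
This proves (7). Summing (6) now gives
$$(\tfrac12-\eta)\sum_jB_j\le K.\tag8$$

**Step 4: bounding $D(Z)$.** First consider a single row $z$ with true law $\rho$, and put $h=\sqrt{\rho/\nu}$. The function $h$ is bounded in terms of $\nu$, and $N_r$ is connected by single-bit changes. Therefore
$$D(z)\le\operatorname{Var}_\nu(h^2)\le C_1\max_{u\sim u'}(h(u)-h(u'))^2,$$
where the maximum is over points of $N_r$ differing in one bit.

Suppose that $u,u'$ differ in bit $j$. Let $\rho'(z)=\rho(z_{-j})\nu(z_j\mid z_{-j})$ and $h'=\sqrt{\rho'/\nu}$, so that $h'(u)=h'(u')$. Relative entropy dominates squared Hellinger distance, and hence
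$$D(z_j\mid z_{-j})=\mathrm{KL}(\rho\|\rho')\ge\mathbb E_\nu(h-h')^2\ge\tfrac12(\min\nu)(h(u)-h(u'))^2.$$
Thus $D(z)\le C_2\sum_jD(z_j\mid z_{-j})$.

Apply this to each row $Z_i$, conditioned on the preceding rows, and then use (D2):
$$D(Z)\le C_2\sum_{i,j}D(X_{j,i}\mid X_{-j,i},Z_{<i})\le C_2\sum_{i,j}D(X_{j,i}\mid X_{-j},X_{j,<i})=C_2\sum_jB_j.$$
Together with (8), this finishes the proof. ∎

**Proof of Theorem 3(a).** We may assume $\varepsilon<1$. First let $P=N_r$ with $r\ge2$, and put $A_j=f_j^{-1}(1)$. Call a matrix *bad* if its rows are in $N_r$ and $X_j\in A_j$ for every $j$.

Among nonnegative measures on bad matrices whose column marginals are pointwise at most $\mu_j^n$, choose one of maximum total mass $t$. Delete from $A_j$ all points at which the marginal constraint is tight. This deletes measure at most $t$. By maximality, every bad matrix loses a column.

If $t>0$, the normalized measure has $K\le r\log(1/t)$. Proposition 7 then gives $\varepsilon\ge t^{Cr}$, as required.

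For general monotone $P$, consider each minimal non-member $1_S$. The projection of $P$ on $S$ is $N_{|S|}$, and the probability that $f_j(X_j)=1$ for all $j\in S$ is at most $\varepsilon$. If $|S|=1$, that column is deterministic, so this event is impossible. Otherwise make the deletions above. Making the deletions for all $S$ produces a polymorphism. ∎

### Two consequences

Fix $p<1/2$. The *edge weight* of $F\subseteq\{0,1\}^n$ is $\Pr[X,Y\in F]$, where the rows of $(X,Y)$ equal $00,10,01$ with probabilities $1-2p,p,p$.

**Corollary 8.** There is $C=C(p)$ such that, for $\varepsilon\le1/2$, every family $F$ of edge weight at most $\varepsilon^C$ satisfies $\mu_p(F\setminus G)\le\varepsilon$ for some intersecting family $G$ depending on at most $\varepsilon^{-C}$ coordinates.

*Proof.* We use the Dinur–Friedgut–Regev theorem as stated in [FR, Theorem 2.1], intersecting the two juntas it provides. There is $a=a(p)$ such that, for $\gamma\le1/2$, a family of edge weight at most $\gamma^a$ is contained, up to measure $2\gamma$, in a $\gamma^{-a}$-junta $T$ of edge weight at most $\gamma$.

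Take $\gamma$ to be a large power of $\varepsilon$. Apply Theorem 3(a) for $N_2$ to $(1_T,1_T)$, on the junta coordinates only, and intersect the two resulting families. ∎

Next fix $p,\rho,\lambda\in(0,1)$, and let $\mathrm Tf(x)=\mathbb E_{z\sim\mu_\rho}f(x\wedge z)$.

**Corollary 9.** Let $0<\varepsilon<1/2$. Suppose that $f\colon\{0,1\}^n\to[0,1]$ and a Boolean function $g$ satisfy, under $\mu_p$,
$$\mathbb E[(1-g)\mathrm Tf]\le\varepsilon,\qquad\Pr[g=1,\ \mathrm Tf\le\lambda]\le\varepsilon.$$
Then $g$ is $O(\varepsilon^c)$-close to a monotone Boolean junta whose size is bounded independently of $n$. The constants in $O(\varepsilon^c)$ depend only on $p,\rho,\lambda$.

*Proof.* Put $A=\{f\ge\lambda/2\}$ and $B=\{g=0\}$. Then $\Pr[x\wedge z\in A,\ x\in B]\le2\varepsilon/\lambda$. The rows of $(x\wedge z,\neg x)$ have support $N_2$. By Theorem 3(a), deleting measure $O(\varepsilon^c)$ leaves sets $A',B'$ with no point of $A'$ below a point of $B'$.

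Let $h$ indicate the upward closure of $A'$. It vanishes on $B'$. If $h(x)=0$ and $\mathrm Tf(x)>\lambda$, then $\mathrm T1_{A\setminus A'}(x)>\lambda/2$. This has probability $O(\varepsilon^c)$ by Markov's inequality. So $g$ is $O(\varepsilon^c)$-close to $h$.

The operator $\mathrm T$ maps each degree-$s$ character of $\mu_{\rho p}$ to $\sigma^s$ times the corresponding character of $\mu_p$, where $\sigma^2=\rho(1-p)/(1-\rho p)<1$. Thus $\mathrm Tf$ has total $L^2$ influence $O(1)$. So does its Lipschitz image $u=\min(\mathrm Tf/\lambda,1)$. Since $\|u-g\|_2^2=O(\varepsilon)$, the Fourier weight of $g$ on degrees at least $k=\lceil1/\varepsilon\rceil$ is $O(\varepsilon)$.

Bourgain's theorem, as stated in [FLMM, Section 3], says that a Boolean function with such a tail of weight at most $\gamma/(C\sqrt k\log^{1.5}k)$ is $\gamma$-close to a $(k/\gamma)^{Ck}$-junta. Hence $g$ is $O(\varepsilon^{1/3})$-close to a junta on a set $J$ of bounded size. Rounding $\mathbb E[h\mid x_J]$ gives a best Boolean approximation to $h$ depending on $J$, and it is monotone. ∎

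## 7. Arbitrary Boolean functions and Arrow's theorem

### A logarithmic junta lemma

**Lemma 10.** Let $\varnothing\ne\Omega_1\subseteq\Omega$ be finite sets. Let $\lambda$ be a law on $\{0,1\}^2\times\Omega$ with support
$$\{(x,x',y):x=x'\text{ or }y\in\Omega_1\}.$$
Suppose that $x,x'$ both have mean $p$, and that $\Pr[x\ne x']<2p(1-p)\Pr[y\in\Omega_1]$. Then there are $c,C>0$ such that the following holds for all $n$ and all $\delta,\eta>0$. If a Boolean function $f$ and a set $E\subseteq\Omega^n$ satisfy, under $\lambda^n$,
$$\Pr[Y\in E]\ge\eta,\qquad\Pr[f(X)=1,\ f(X')=0,\ Y\in E]\le\delta,$$
then $f$ is $C\delta^c/\eta$-close to a Boolean function of at most $C\log(2/\eta)$ coordinates.

*Proof.* Define $\lambda'$ by sampling $x$ and $y$ independently from their marginals. If $y\in\Omega_1$, then with probability $t$ let $x'$ be a fresh $p$-biased bit. In all other cases let $x'=x$. Choose $t\in(0,1)$ so that $\Pr[x\ne x']$ is unchanged.

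Regard $(x,x')$ as a single coordinate. Then $\lambda,\lambda'$ have the same marginals and the same support. The support is down-closed if the distinguished letters are $(0,0)$ and any element of $\Omega_1$.

Under $\lambda'^n$, the set $R$ of resampled rows has law $\mu_a$, where $a=t\Pr[y\in\Omega_1]$. Lemma 6 gives
$$\mathbb E[1_E(Y)\,I(R)]\le\delta^c.$$
By Markov's inequality, the family $\mathcal R=\{R:I(R)\le2\delta^c/\eta\}$ has $\mu_a$-measure at least $\eta/2$.

We now cover almost all of $[n]$ by $q=\lceil2/a\rceil$ members of $\mathcal R$. This is a form of Talagrand's control by several points, and we prove it by a sequential coupling in the style of Marton.

Sample $R_1,\dots,R_q$ one coordinate at a time, each from $\mu_a$ conditioned on $\mathcal R$. Let $a_{s,i}$ be the conditional probability of $i\in R_s$, given the earlier coordinates of $R_s$. If all $a_{s,i}\ge a/2$, their sum is at least 1, and we couple the choices so that some $R_s$ contains $i$. Otherwise we make the choices independently.

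For each $s$, the chain rule gives $\sum_i\mathbb E\,d(a_{s,i}\|a)\le\log(2/\eta)$. The expected number of uncovered coordinates is therefore at most
$$q\log(2/\eta)/d(\tfrac a2\|a).$$
Fix an outcome satisfying this bound. Subadditivity gives $I(\bigcup_sR_s)\le2q\delta^c/\eta$, and rounding finishes the proof. ∎

### A common first step

In the two remaining proofs, $c,C$ denote positive constants depending only on $P,\mu$, which may change from line to line. They do not depend on a further large constant $M$, chosen at the end. We may assume that $\varepsilon>0$ is sufficiently small.

Consider the distances of $f_1,\dots,f_m$ from the nearest constant. One of the $m+1$ intervals
$$\big(\varepsilon^{M^{-t}},\varepsilon^{M^{-t-1}}\big],\qquad t=0,\dots,m,$$
contains none of them. Write this interval as $(\eta^M,\eta]$. Replace each $f_j$ that is $\eta^M$-close to a constant by that constant. Now:

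- the error is at most $C\eta^M$;
- every nonconstant $f_j$, $1\le j\le m$, takes each value with probability at least $\eta$;
- $\eta\le\varepsilon^{M^{-m-1}}$.

It suffices to find a polymorphism within distance $O(\eta)$.

### Proof of Theorem 3(b)

Write the condition as $f_0(X_0)=g(f_1(X_1),\dots,f_m(X_m))$, where $X_0$ is obtained by applying $g$ to each row. Variables on which $g$ does not depend can be ignored.

If $g$ is constant, an error below 1 is zero. If $g$ depends on one variable, redefine $f_0$ to satisfy the identity. If $g$ is affine in at least two variables, use the linearity test of [AF]: for a parity predicate of arity at least three and any full-support distribution, error $\varepsilon$ implies distance $O(\varepsilon)$ from a polymorphism.

We may thus assume that $g$ is not affine. Let $N$ be the set of variables whose flipping always flips $g$. Then
$$g(x)=g'(x_{[m]\setminus N})\oplus\bigoplus_{j\in N}x_j,$$
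with $g'$ nonconstant. Perform the common first step. Call $j$ *relevant* if $g$ still depends on its $j$th variable after substituting the values of all constant functions among $f_1,\dots,f_m$.

**Relevant variables outside $N$.** Fix such a $j$. Let $\Omega=\{0,1\}^{[m]\setminus\{j\}}$, and let $\Omega_1$ consist of the assignments on which $g$ is insensitive to $j$. This set is nonempty because $j\notin N$.

Sample the inputs $(x,y)$ of $g$ from $\mu$, where $x$ is the $j$th input. If $y\in\Omega_1$, then with a small fixed probability resample $x$ conditionally on $y$ to obtain $x'$. In all other cases put $x'=x$. This law satisfies the assumptions of Lemma 10. Moreover, $(x',y)$ has the same law as $(x,y)$, and $g(x',y)=g(x,y)$.

Choose $b\in\Omega$, consistent with the constant functions, on which $g$ is sensitive to $j$. Let $E$ be the event that $f_l(X_l)=b_l$ for all $l\in[m]\setminus\{j\}$. Lemma 6 gives $\Pr[E]\ge\eta^C$.

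If $E$ holds and $f_j(X)\ne f_j(X')$, one of the two matrices violates the identity, because they have the same column $X_0$. This has probability at most $C\eta^M$. By Lemma 10, $f_j$ is $C\eta^{cM-C}$-close to a junta on $C\log(1/\eta)$ coordinates.

Replace all these functions by their juntas, and let $J$ be the union of the junta sets. Every assignment in $P^J$ to the rows in $J$ has probability at least $\eta^C$. Conditioned on any such assignment, the error is therefore at most $C\eta^{cM-C}$.

**The remaining functions.** Fix the rows in $J$. This fixes $g'((f_j(X_j))_{j\notin N})$. Hence
$$f_0(X_0)\oplus\bigoplus_{j\in N}f_j(X_j)$$
equals a fixed bit except with probability $C\eta^{cM-C}$.

Since $g'$ is nonconstant, the row law of $(x_j)_{j\in N\cup\{0\}}$ has full support on a cube. Apply Lemma 6 to each output pattern of the wrong parity. The same conclusion follows, with new constants, when these columns are sampled independently.

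If the XOR of independent bits is $\gamma$-close to a constant, then so is each bit. Thus each restricted function $f_j$, $j\in N\cup\{0\}$, is $C\eta^{cM-C}$-close to a constant. This holds for every restriction, so we can replace these functions by $J$-juntas at that cost.

The error event now depends only on the rows in $J$, and its probability is at most $C\eta^{cM-C}$. Choose $M$ large, and then $\varepsilon$ small. This probability is then less than that of any assignment in $P^J$, so the error event is empty. The total change in each function is $O(\eta)$. ∎

### Proof of Theorem 3(c)

Perform the common first step on all the pairwise aggregation functions. A tournament is transitive exactly when it has no cyclic triangle.

Fix three candidates and orient their comparisons cyclically, negating inputs and outputs where necessary. The row $(x_1,x_2,x_3)$ has support $\{0,1\}^3\setminus\{000,111\}$. The outputs of the corresponding functions $f_1,f_2,f_3$ must not all be equal.

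Suppose first that one function is constant, say $f_3\equiv v$. Then $f_1$ or $f_2$ is the constant $1-v$. Otherwise Lemma 6 would give $\Pr[f_1=f_2=v]\ge\eta^C$, contradicting the error bound for large $M$. So the constraint for this triple holds identically. It will continue to hold, since we never modify the constant functions.

Suppose instead that none of the three is constant. With a small fixed probability, resample $x_1$ given $(x_2,x_3)$. Otherwise resample $x_3$ given $(x_1,x_2)$. The resulting row $(x_1',x_2,x_3')$ has the original law. The triple $(x_1,x_1',(x_3,x_3'))$ satisfies the assumptions of Lemma 10, with $\Omega=\{0,1\}^2$ and $\Omega_1=\{00,11\}$.

By Lemma 6, the event $E=\{f_3(X_3)=1,\ f_3(X_3')=0\}$ has probability at least $\eta^C$. If also $f_1(X_1)=1$ and $f_1(X_1')=0$, then either value of $f_2(X_2)$ violates one of the two constraints. Lemma 10 shows that $f_1$ is $C\eta^{cM-C}$-close to a junta on $C\log(1/\eta)$ coordinates. The same argument applies to $f_2$ and $f_3$.

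Replace every function occurring in a triple of the second kind by one such junta, and let $J$ be the union of the junta sets. The error event now depends only on the rows in $J$ and has probability at most $C\eta^{cM-C}$. As in part (b), it is empty for large $M$ and small $\varepsilon$. ∎

## 8. What remains open

We have not proved a polynomial bound for every Boolean predicate. Theorem 3, together with the known parity case, covers linearity testing, AND testing, graphs of Boolean functions, Arrow's theorem and intersecting families.

Theorem 2 also does not cover all the graph powers in [FR]. For $K_3^d$, the two contraction constants in Section 4 sum to exactly 1, so the argument gives no bound.
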